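\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}\def\p{\partial}\def\les{\lesssim}\def\th{\theta}\def\si{\sigma}
\def\fe{\mathfrak e}\def\fg{\mathfrak g}\def\fa{\mathfrak a}\def\fX{\mathfrak X}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sD{\mathsf D}
\def\cA{\mathcal A}\def\cL{\mathcal L}\def\cE{\mathcal E}\def\cO{\mathcal O}
\def\br{\mathbf r}\def\bn{\mathbf n}\def\bx{\mathbf x}\def\S{\mathbb S^2}\def\LL{\mathbb L}
\def\diag{\operatorname{diag}}\def\dv{\operatorname{div}}
\def\sz#1{[\![\dot Z]\!]_{#1}}

\begin{document}
\title[Global shock waves and Landau's law]{Global shock waves and Landau's law for $3$-D compressible Euler flows}
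\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an open class of small, smooth, compactly supported perturbations of a constant state, we construct a solution of the full three-dimensional compressible Euler equations which exists for all time in an exterior region containing the leading wave. The flow is smooth at first, forms a shock after an exponentially long time, and then continues as an entropy solution. The strength of the shock decays like $t^{-1}(\log t)^{-1/2}$, as predicted by Landau, with a constant determined to leading order by the radiation field of the data. No symmetry is assumed, and the jump conditions for mass, momentum and energy all hold.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
A weak sound pulse sent out from a bounded region of $\mathbb R^3$ is expected to pass through three stages. It steepens until its gradient blows up, a shock grows out of the singularity, and the shock then decays. Landau \cite{La} predicted in 1945 that in the last stage the shock has strength of order $t^{-1}(\log t)^{-1/2}$ and runs ahead of the sound cone by a distance of order $(\log t)^{1/2}$; see also Whitham \cite{Wh}. Without symmetry, the three stages have been studied separately.
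\begin{enumerate}
\item \emph{Formation.} Breakdown was proved by Sideris \cite{Si}, and the sharp lower bound on the lifespan by John \cite{Jo} and H\"ormander \cite{Ho}. The mechanism was described by Alinhac \cite{Al99} and Christodoulou \cite{Ch07}; see also \cite{CM,LS,BSV}. Klainerman, Wang, Yang and Yu \cite{KWYY} showed that every nontrivial small compactly supported irrotational profile leads to a shock, at the time predicted by its radiation field. Portions of the boundary of the classical development were constructed by Abbrescia--Speck \cite{AS1,AS2} and Shkoller--Vicol \cite{SV}.
\item \emph{Development.} A shock was continued for a short time after its birth by Lebaud \cite{Le} in one dimension, and in \cite{Yi,CL,BDSV} under symmetry. Without symmetry, Christodoulou \cite{Ch19} solved a restricted problem in which the jumps of entropy and vorticity are neglected. Local existence for shocks already present in the data is due to Majda \cite{Ma}, and uniformly for weak shocks to M\'etivier and Francheteau \cite{Me90,FM}.
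\item \emph{Decay.} Ginsberg and Rodnianski \cite{GR} proved Landau's law for the irrotational model. They start at a late time, from data which already contain two nearly spherical shocks.
\end{enumerate}
In this paper we follow one solution of the full Euler system through all three stages. Thus we answer, for the leading shock, the question of what becomes of singularities such as those of \cite{KWYY}.

\subsection{Set-up}
We consider the conservation laws
\begin{equation}\label{euler}
\begin{gathered}
\p_t\rho+\dv(\rho v)=0,\qquad \p_t(\rho v)+\dv(\rho v\otimes v)+\nabla p=0,\\
\p_t\big(\rho (e+\tfrac12|v|^2)\big)+\dv\big((\rho (e+\tfrac12|v|^2)+p)v\big)=0
\end{gathered}
\end{equation}
in $\mathbb R^{1+3}$, with a smooth equation of state and positive temperature. Fix a rest state with pressure $\bar p$ and entropy $\bar S$, and choose units in which its density and its sound speed $\mathsf c$ equal $1$. We assume that $\wp=1+(\p\mathsf c/\p p)_S$ is positive at this state. For a polytropic gas $\wp=(\gamma+1)/2$. The unknown is $U=(p-\bar p,v,S-\bar S)$, and
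\begin{equation}\label{data}
U(0,\cdot)=\ve\,(p_0,v_0,S_0),\qquad (p_0,v_0,S_0)\in C_0^\infty(\{|\bx|<1\}).
\end{equation}
We write $\bx=r\omega$, $q=r-t$ and $s=\ve\log t$.

For smooth solutions, \eqref{euler} is a symmetric hyperbolic system with symbol
\begin{equation}\label{symbol}
A(\tau,\mathbf k)=(\tau+v\cdot\mathbf k)\diag\big((\rho\mathsf c^2)^{-1},\rho I,1\big)+E(\mathbf k),\qquad E(\mathbf k)(\dot p,\dot v,\dot S)=(\mathbf k\cdot\dot v,\dot p\,\mathbf k,0).
\end{equation}
It has two simple acoustical speeds $\lambda_\pm$, and a linearly degenerate material speed $\lambda_0$ of multiplicity three. Causal notions refer to the acoustical metric.

\subsection{The radiation field}
Define
\[
F(q,\omega)=-\frac{\wp}{4\pi}\,\p_q\int_{\bx\cdot\omega=q}(p_0+\omega\cdot v_0)\,dS .
\]
Then $F/\wp$ is the Friedlander radiation field of the linearized pressure. Let $w_B(s,q,\omega)$ be the entropy solution of $\p_sw+w\p_qw=0$ with data $F$. Its characteristics are the lines $q=u+sF(u,\omega)$. Primes denote $q$-derivatives.

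\begin{definition}\label{adm}
The profile $F$ is \emph{admissible} if there are smooth functions $q_1<q_0<q_*$ on $\S$ such that the following holds for each $\omega$, with $w_B$ computed from the data on $[q_1,\infty)$.
\begin{enumerate}
\item $F(q_0)=0$, $F'>0$ on $[q_1,q_0]$, and $M(\omega):=\int_{q_0}^\infty F\,dq>0$.
\item On $[q_1,\infty)$, $F'$ attains its minimum only at $q_*$, and $F'(q_*)<0<F'''(q_*)$. We put $\tau_*(\omega)=-1/F'(q_*)$.
\item For $s>\tau_*$, $w_B$ has exactly one discontinuity $q=\varphi_B(s,\omega)$. It never meets the characteristic $u=q_0$, and $1+sF'(u)>0$ on every characteristic not absorbed before time $s$.
\end{enumerate}
\end{definition}

Since the area to the right of $q_0$ is conserved, $\varphi_B\sim\sqrt{2Ms}$. Admissibility is an open condition on the data. Indeed, (3) follows from (2) for $s$ near $\tau_*$, and from (1) once $s$ is large, so it only has to be checked on a compact range of $s$.

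\begin{remark}
Take $v_0=0$ and $p_0=\exp(-1/(1-|B\bx|^2))$ on the ellipsoid $|B\bx|<1$, for any invertible matrix $B$. In each direction $F$ is a rescaling of $f(q)=q\,e^{-1/(1-q^2)}$. On $(0,1)$, $f''$ has the sign of $q^4+4q^2-3$. So $\{1+sf'<0\}\cap(0,1)$ is a single interval for $s>\tau_*$, and $F$ is admissible. The data may therefore be far from spherical. Any entropy $S_0$ and any divergence-free velocity can be added, since they do not change $F$.
\end{remark}

\subsection{Main theorem and strategy of the proof}
Let $\Omega=\{t\ge0,\ r\ge t+q_1(\omega)\}$. At late times the inner boundary of $\Omega$ turns out to be spacelike, so no boundary condition is needed there.

\begin{theorem}[Main Theorem]\label{main}
Let $F$ be admissible and $k\ge2$. If $\ve>0$ is sufficiently small, then \eqref{euler}, \eqref{data} has a bounded weak solution on all of $\Omega$ with the following properties.
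\begin{enumerate}
\item There is a function $t_c(\omega)$, with $\ve\log t_c\to\tau_*$ uniformly as $\ve\to0$, and a hypersurface $\Gamma=\{t>t_c(\omega),\ r=t+\varphi(t,\omega)\}$, such that $U$ is locally Lipschitz off $\overline\Gamma$. The solution is classical for $t<\min t_c$, and its gradient blows up along the edge of $\Gamma$.
\item $\Gamma$ is of class $C^k$, and $U$ is $C^k$ up to $\Gamma$ from both sides. The Rankine--Hugoniot conditions for \eqref{euler} and the Lax inequalities hold on $\Gamma$, and the entropy increases across it.
\item As $\ve\to0$ with $s>0$, $q$, $\omega$ fixed, $\ve^{-1}\wp\,t\,(p-\bar p)\to w_B$ at every point of continuity of $w_B$.
\item There is a function $M_\ve$, with $M_\ve\to M$ in $C^k(\S)$ as $\ve\to0$, such that as $t\to\infty$
\[
\varphi=\sqrt{2M_\ve(\omega)\,\ve\log t}+O(1),\qquad
[p]=\frac1{\wp\,t}\sqrt{\frac{2M_\ve(\omega)\,\ve}{\log t}}\,\Big(1+O\big((\ve\log t)^{-1/2}\big)\Big).
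\]
Behind the shock, $p-\bar p=\dfrac{r-t+O(1)}{\wp\,t\log t}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem concerns the leading shock. We prove nothing about the interior region, where vorticity is left behind, or about the rear shock of Landau's $N$-wave, which eventually feels that region. Profiles for which several shocks merge in $\Omega$ are not covered. We do not claim uniqueness among weak solutions.
\end{remark}

\subsubsection*{Step 1: The classical solution.}
We solve in acoustical coordinates up to the \emph{crease}, where the shock is born, and up to the Cauchy horizon which issues from it. As in \cite{Ch07}, the top-order energies may degenerate at a rate independent of their order, and lower orders are recovered by integration. Alinhac's good unknown \cite{Al89} avoids a loss of derivatives.

\subsubsection*{Step 2: An energy estimate for weak shocks.}
In the anisotropic scaling of nonlinear acoustics \cite{ZK}, the linearized shock problem does not degenerate with the strength of the shock. We find a first-order derivative of the solution which satisfies a dissipative boundary condition, and whose trace is the angular Laplacian of the front. This gives an estimate by integration by parts alone. Uniform estimates were first obtained, microlocally, in \cite{Me90}; energy integrals for gas-dynamical shocks go back to Blokhin, see \cite{BT}.

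\subsubsection*{Step 3: Birth of the shock.}
We construct an approximate solution whose error vanishes to high order at the crease and is exponentially small in $\ve$. We then correct it by singular weighted estimates. This scheme is modelled on \cite{Al89,Ch19}. Here the shock also emits entropy and vorticity, so there are two weak discontinuities to follow, and all estimates must be uniform in $\ve$.

\subsubsection*{Step 4: Decay.}
Step 2 shows that high norms grow at most like a power of $t$ which does not depend on their order. By interpolation the solution obeys Burgers' equation up to an error which decays like a power of $t$. This closes the estimates for all time.

\subsection{Organization of the paper}
Section \ref{prelim} treats the initial phase. Sections \ref{causal}--\ref{decay} carry out Steps 1--4, and Section \ref{proof} completes the proof.

Bounds on ``all derivatives'' refer to a large finite number of derivatives. Each step loses finitely many, and the numbers are fixed in Section \ref{proof}, before $\ve$. The symbol $o(1)$ refers to $\ve\to0$. We use local coordinates $y=(y^a)$ and local frames on $\S$. A partition of unity, which only produces lower-order terms, is understood.

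\section{Preliminary control of the solutions}\label{prelim}

Let $\br=(1,\omega,0)$, and normalize the inner product so that $|\br|=1$. At the rest state, $A(dq)=\diag(0,-\sD)$ with respect to $\mathbb R\br\oplus\br^\perp$, where $\sD=\diag(2,1,1,1)$. We call the two parts \emph{fast} and \emph{slow}. Let $\tau_0^{-1}=\max(-F')$, the maximum being over all $(q,\omega)$. Put $s_1=\tau_0/2$ and $s_2=3\tau_0/4$.

\begin{proposition}\label{early}
Fix $q_2>0$. For small $\ve$ the solution is smooth in $\{q\ge-q_2,\ t\le e^{s_2/\ve}\}$. Write $U=\frac{\ve}{\wp t}(w\br+t^{-1/2}z)$ with $z\perp\br$. On compact subsets of $0<s\le s_2$, $w$ converges to the classical solution of Burgers' equation with data $F$, and $z=O(\ve^{-C}t^{-1/2})$, with all derivatives in $(s,q,y)$.
\end{proposition}

\begin{proof}
Put $Y=(w,z)$ and $\zeta=\log t$. Multiply the fast and slow equations by $\wp t^2/\ve$ and $\wp t^{3/2}/\ve$ respectively. We obtain a symmetric system $\sA^0\p_\zeta Y+\sA^1\p_qY+\sA^a\p_aY+\sB Y=0$ with $\sA^0>0$ and
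\[
\sA^0=\diag(1,t^{-1})+O(\ve/t),\quad \sA^1=\diag(\ve w,-\sD)+O(\ve t^{-1/2}),\quad \sA^a,\sB=O(t^{-1/2}).
\]
Fix $t_0$ large. By linear theory and Friedlander's expansion \cite{Ho}, $Y(t_0)=(F,0)+O(t_0^{-1/2})+o(1)$ on bounded ranges of $q$, with all derivatives.

Assume that $Y$ stays within distance $1$ of $(w_B,0)$ in $C^{k/2+1}$. Work in $q\ge-C'+Cs$, whose boundary is spacelike. Commute with $\p=(\p_\zeta,\p_q,\p_y)$, and let $I=\sum_{|\gamma|\le k}\int e^q\sA^0\p^\gamma Y\cdot\p^\gamma Y$. The weight $e^q$ gives
\[
\frac{dI}{d\zeta}+c\int|\p^{\le k}z|^2\les(\ve+t^{-1/2})\Big(1+\int|\p^{\le k}Y|^2\Big).
\]
The terms in $z$ are absorbed when $t_0$ is large and $\ve$ is small. Hence $I$ and $\iint|\p^{\le k}z|^2$ are bounded for $s\le s_2$, and $Y$ is bounded in $C^{k-3}$. The equations now read $\p_\zeta w+\ve w\p_qw=O(t^{-1/2})$ and $\p_qz=O(t^{-1/2})$ in $C^{k-4}$, with $z=0$ for $q\ge1$. Integrating them improves the assumption. Letting $\ve\to0$ and then $t_0\to\infty$ gives the claim.
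\end{proof}

For $s\ge s_1$ we rescale $z$ and write
\[
U=\wp^{-1}a\,(w\br+a^{1/2}z),\qquad a=\ve/t,\qquad h=(\ve t)^{-1/2},\qquad \fe=e^{-s_1/(3\ve)}.
\]
The system becomes
\begin{equation}\label{slow}
\begin{gathered}
\sA^0\p_sY+\sA^1\p_qY+h\sA^a\p_aY+\sB Y=0,\qquad h,\sB=O(\fe),\\
\sA^0=\diag(1,0)+O(\fe),\quad \sA^1=\diag(w,-\sD)+O(\fe),\quad
\sA^a=\begin{pmatrix}0&(b^a)^T\\ b^a&0\end{pmatrix}+O(\fe).
\end{gathered}
\end{equation}
Here $\sA^0>0$ and $|b^a\eta_a|\approx|\eta|$. The terms $O(\fe)$ are smooth functions of $(s,q,y,Y)$, all of whose derivatives are $O(t^{-1/3})$ for $|q|\les s$.

\section{Causal geometry up to the crease}\label{causal}

In this section we absorb $h$ into $\sA^a$, and $i$ ranges over $\{s,a\}$. Let $\lambda=w+O(\fe)$ be the largest root of $\det(\sA^1-\eta_a\sA^a-\lambda\sA^0)$. We introduce an acoustical function $u$ through
\[
q=\Phi(s,u,y),\qquad \p_s\Phi=\lambda|_{\eta=\p_y\Phi},\qquad \mu=\p_u\Phi.
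\]
At $s=s_1$ we let $\Phi$ be the Burgers flow, with the label shifted so that $u=0$ is a characteristic slightly to the left of $q_1(y)$. The solution is trivial for large $u$. Then \eqref{slow} reads
\begin{equation}\label{geo}
\cL Y+\mu\sB Y=0,\qquad \cL=\mu\sA^i\p_i+\cA\p_u,\qquad \cA=\sA^1-\Phi_i\sA^i\le0 .
\end{equation}
The kernel of $\cA$ is spanned by a vector $\tilde\br=(1,0)+O(\fe)$. Pairing \eqref{geo} with $\tilde\br$ and dividing by $\mu$ gives the first of the relations
\begin{equation}\label{transp}
\p_sw=O(\fe),\qquad \p_s\Phi-w=O(\fe),\qquad \p_uz=O(\fe).
\end{equation}
Their right-hand sides are smooth functions of $Y,\Phi$ and their first derivatives.

A Lipschitz graph $s=T(u,y)$ is \emph{causal} if $\mathcal M=\mu(\sA^0-T_a\sA^a)-T_u\cA\ge0$ almost everywhere on it. Since $du$ is null, this means $T_u\ge\mu\hat\kappa$, where $\hat\kappa=O(\fe)$ is a smooth function of $(s,y,\Phi,Y,\Phi_y,T_y)$. Fix a large $s_3$ and a large Lipschitz constant. We call $T$ \emph{good} if it has this Lipschitz constant, $s_2\le T\le s_3$, and the following holds. On $\{s_1\le s\le T\}$ there is a smooth solution with $\mu>0$, within a small fixed distance of the Burgers flow in $C^{k/2+2}$, and the graph is causal.

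\begin{lemma}\label{top}
There is $N$, independent of $k$, such that below any good graph $(Y,\Phi)$ is bounded in $C^{k-N-3}$, uniformly in $T$ and $\ve$. Moreover \eqref{transp} and $z=O(\fe)$ hold in $C^{k-N-4}$.
\end{lemma}

\begin{proof}
Put $d=T-s$. We have $\p_s\mu\le-c$ wherever $\mu<1/2$, so $\mu\ge cd$. For $|\gamma|=k$ let
\[
f=\p^\gamma\Phi,\qquad V=\p^\gamma Y-fY_u/\mu .
\]
Then $|\p^\gamma Y|\les|V|+|f|/d$. Apply $\p^\gamma$ to \eqref{geo}. The terms with $k+1$ derivatives are
\begin{equation}\label{good}
\cL\p^\gamma Y+f_u(\sA^iY_i+\sB Y)-f_i\sA^iY_u=\cL V+f\cL(Y_u/\mu).
\end{equation}
Differentiating \eqref{slow} in $q$ shows that $\cL(Y_u/\mu)=O(1/\mu)$. Up to $O(\fe)$, \eqref{geo} consists of $\mu w_s+(w-\Phi_s)w_u=0$ and $z_u=0$. By \eqref{transp}, every remaining Leibniz term other than $(\p^\gamma w)w_u$ therefore carries a factor $\fe$. The same applies to the equation for $\Phi$. Thus, with $C$ independent of $k$,
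\[
|\cL V|+|(\p_s-\lambda_\eta\cdot\p_y)f|\le C(|V|+|f|/d)+C_k\,\fe\,\big(1+|\p^{\le k}(Y,\Phi)|\big).
\]

Let $\|\cdot\|$ be the spacetime $L^2$ norm with weight $d^{2N}e^{2Nu}$. The energy identity for $V$ has the bulk term $2N(\mathcal M/d-\cA)V\cdot V$. Below the graph, the causal condition holds after replacing $T_u$ by $T_u+C\fe d$. The Cauchy--Schwarz inequality for the resulting nonnegative form, applied to $V$ and $\tilde\br$, gives $\mathcal MV\cdot V/d\ge c|V_w|^2-C\fe|V|^2$. Also $-\cA V\cdot V\ge c|V_z|^2-C\fe|V|^2$, and the flux through $u=0$ has a good sign. For $f$ we use the weight divided by $d$. Lower derivatives are controlled by Hardy's inequality in $s$, and the terms at $s=s_1$ by Proposition \ref{early}. Summing over $\gamma$,
\[
N\big(\|V\|^2+\|f/d\|^2\big)\le (C+C_{k,N}\fe)\big(\|V\|^2+\|f/d\|^2\big)+C_{k,N}.
\]
Fix $N>2C$. Then $d^N\p^k(Y,\Phi)$ is bounded in $L^2$. Applying Hardy's inequality $N$ times in $s$, and then Sobolev's inequality, gives the bound in $C^{k-N-3}$. Finally, integrate $\p_uz=O(\fe)$ along curves which leave the point towards large $u$, with $ds/du=-C\fe$.
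\end{proof}

By \eqref{transp}, the distance to the Burgers flow is then $o(1)$. This improves the assumption in the definition of a good graph.

\begin{proposition}\label{classical}
There are functions $(\bar Y,\bar\Phi)$ on $s_1\le s\le s_3$ which converge to the Burgers flow with all derivatives, satisfy \eqref{transp} and $\bar z=O(\fe)$, and have the following properties.
\begin{enumerate}
\item Near $s=\tau_*$, the set $\{\mu=\p_u\mu=0\}$ is a sphere $\{s=s_c(y),u=u_c(y)\}$, the crease. On it $\p_u^2\mu\ge c$, $\p_s\mu\le-c$ and $\p_u\bar w\le-c$.
\item They solve \eqref{geo}, with $\mu>0$, below a graph $T^0$ through the crease. For $u\le u_c$ this graph is the incoming null hypersurface issuing from the crease, the horizon. For $u>u_c$ it lies strictly above the time at which the Burgers shock absorbs the characteristic $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Solutions below two good graphs agree on the overlap, by uniqueness in domains of dependence. So the maximum of two good functions is good. Let $T^*$ be the supremum of all good functions. The bounds of Lemma \ref{top} hold below $T^*$. Extend the three $O(\fe)$ quantities $z$, $\p_sw$, $\p_s\Phi-w$ by Stein's operator \cite{St}, and recover $w$ and $\Phi$ by integration in $s$. This defines $(\bar Y,\bar\Phi)$. Assertion (1) follows from Definition \ref{adm}(2) and the implicit function theorem.

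For $u\le u_c$, let $T^0$ solve the Hamilton--Jacobi equation $T_u=\mu\hat\kappa$ with $T=s_c$ at $u=u_c$. It exists on the whole range of $u$ because $\hat\kappa=O(\fe)$.

For $u\ge u_c$ and the Burgers flow, the absorption time is increasing in $u$ and is smaller than the time at which $\mu$ vanishes. Near the crease these two times are $\tau_*+\alpha(u-u_c)^2$ and $\tau_*+3\alpha(u-u_c)^2$ to leading order, with $\alpha>0$. Choose a strictly increasing function between them, equal to $\tau_*+2\alpha(u-u_c)^2$ near the crease, and translate it to pass through the true crease. This defines $T^0$. It is causal, and $\mu>0$ below it.

It remains to show that $T^*\ge T^0$. For $\delta>0$ the graphs $T^\delta=\max(s_2,T^0-\delta\exp(-\fe^{1/2}u))$ are strictly spacelike for $(\bar Y,\bar\Phi)$, and $\mu>0$ on them. If $T^\delta\le T^*$, local existence continues the solution beyond $T^\delta$. Then $T^{\delta'}$ is good for $\delta'<\delta$ close to $\delta$. Hence $T^\delta\le T^*$ for all $\delta>0$.
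\end{proof}

Above $T^0$ the functions $(\bar Y,\bar\Phi)$ need not solve \eqref{geo}. Their residual is $O(\fe)$ and vanishes to high order on the graph.

\section{An energy estimate for weak shocks}\label{weak}

\subsection{The jump conditions}
Use coordinates $(\th,x,y)$, where $\th$ is a time function, and write the system as $A^0\p_\th U+A^1\p_xU+A^a\p_aU=0$. Let $G(U,\eta)=(A^0)^{-1}(A^1-\eta_aA^a)$, with eigenvalues $\lambda_j$ and projections $P_j$.

Consider a shock $x=\varphi(\th,y)$ with state $U^+$ ahead and $U$ behind. Average the Jacobians of the fluxes over the segment between the two states. The Rankine--Hugoniot conditions become $(\hat G-\varphi_\th)(U-U^+)=0$, with $\eta=\p_y\varphi$. The matrix $\hat G$ is symmetric in the two states and equals $G$ when they coincide. For a weak outgoing shock the conditions are therefore equivalent to
\begin{equation}\label{RH}
\varphi_\th=\hat\lambda,\qquad (I-\hat P)(U-U^+)=0,
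\end{equation}
where $\hat\lambda,\hat P$ differ from $\lambda_+,P_+$ at the mean state by $O(|U-U^+|^2)$.

Suppose that, to leading order, $A^0\br\cdot\br=1$, $A^1=\diag(0,-\sD)$ and $A^a\br\cdot\br=0$. Let $b^a$ be the slow part of $A^a\br$, and let $\wp_c=\p_U\lambda_+\cdot\br$. Differentiating the eigenvalue equation shows that the slow part of $(\p_{\eta_a}P_+)\br$ is $-\sD^{-1}b^a$. Also $U-U^+=2\wp_c^{-1}(\lambda_+(U)-\varphi_\th)\br$ to leading order. So for a variation $\dot U=\dot w\br+\dot z$, the principal part of the linearization of \eqref{RH} is
\begin{equation}\label{linRH}
\dot\varphi_\th=\tfrac12\wp_c\dot w,\qquad \dot z=-2\wp_c^{-1}(\lambda_+(U)-\varphi_\th)\,\sD^{-1}b^a\p_a\dot\varphi .
\end{equation}

\subsection{The estimate}
Consider a domain in $\{(\th,\xi,y):\xi\le0\}$ whose boundary on $\xi=0$ is $\Gamma=(\text{interval})\times\S$. Let $D_0=\alpha_0\p_\th$, $D_1=\alpha_1\p_\xi$ and $D_a=\alpha_2\p_a$, where $\alpha_0$ is independent of $\xi$, and $\alpha_2$ and all $D_\beta\log\alpha_i$ are bounded. We write $D$ for the tangential fields $D_0,D_a$, and $\bar D$ for all the fields. Given a function $\varpi$, set
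\[
\|f\|^2=\int e^{-2N\varpi}|f|^2\frac{d\th\,d\xi\,dy}{\alpha_0\alpha_1},\qquad |f|_\Gamma^2=\int_\Gamma e^{-2N\varpi}|f|^2\frac{d\th\,dy}{\alpha_0}.
\]
Let $\LL=\sA^\beta D_\beta+\sB$, with $\sA^\beta$ symmetric. We assume the following.
\begin{itemize}
\item The coefficients and their first $\bar D$-derivatives are bounded, $\sA^\beta D_\beta\varpi\ge c$, and the energy flux through the rest of the future boundary is outgoing.
\item On $\Gamma$ we have $D_0\varpi\ge c$, $D_a\varpi=o(1)$ and, up to $o(1)$,
\[
\sA^0=\diag(1,0),\qquad \sA^1=\diag(\beta,-\sD),\qquad \sA^a=\begin{pmatrix}0&(b^a)^T\\ b^a&0\end{pmatrix},
\]
where $\beta\ge c$, $\sD\ge c$ and $|b^a\eta_a|\ge c|\eta|$.
\end{itemize}

\begin{lemma}\label{shocklemma}
Let $Y=(w,z)$ and $\psi(\th,y)$ vanish initially with their derivatives. Suppose that $\LL Y=f$ and that on $\Gamma$
\begin{equation}\label{bc}
D_0\psi=\tfrac12w+g_0,\qquad z=-2\beta\,\sD^{-1}b^aD_a\psi+g_1,
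\end{equation}
up to terms $o(1)Y+o(1)D_a\psi+O(1)\psi$ whose coefficients have bounded $D$-derivatives. For $N$ large and then $\ve$ small,
\[
N\|\bar D^{\le1}Y\|^2+|\bar D^{\le1}Y|_\Gamma^2+|D^{\le2}\psi|_\Gamma^2\les N^{-1}\|\bar D^{\le1}f\|^2+|f|_\Gamma^2+|D^{\le1}g|_\Gamma^2 .
\]
The constant does not depend on $N$.
\end{lemma}

\begin{proof}
The energy identity gives, for any $V$,
\begin{equation}\label{basic}
N\|V\|^2+|V_w|_\Gamma^2\les|V_z|_\Gamma^2+N^{-1}\|\LL V\|^2 .
\end{equation}
Let $\mathfrak B=|DY|_\Gamma^2+|D^2\psi|_\Gamma^2$. By Hardy's inequality in $\th$, lower-order traces are $O(N^{-2}\mathfrak B)$. Let $\mathfrak R$ be the right-hand side of the claimed estimate, plus $N^{-1}\|\bar D^{\le1}Y\|^2+(N^{-2}+o(1))\mathfrak B$. Modulo terms whose squared norm is $O(\mathfrak R)$, the equations on $\Gamma$ are
\[
D_0w+\beta D_1w+b^a\cdot D_az=0,\qquad \sD D_1z=b^aD_aw .
\]
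Take $V=(D_0+\beta D_1)Y$, with $\beta$ extended into the domain. By \eqref{bc}, to the same accuracy,
\[
V_z=-2\beta\sD^{-1}b^aD_aD_0\psi+\beta\sD^{-1}b^aD_aw=0,\qquad
V_w=2\beta\,(b^a\cdot\sD^{-1}b^{a'})\,D_aD_{a'}\psi .
\]
So \eqref{basic} bounds $|V_w|_\Gamma^2$ by $\mathfrak R$. The operator in $V_w$ is elliptic on $\S$, and hence $|D_aD_{a'}\psi|_\Gamma^2\les\mathfrak R$.

Next take $V=D_aY$. Its slow trace has just been bounded, by \eqref{bc}. So \eqref{basic} bounds $D_aw$, and therefore $D_aD_0\psi$. This bounds the slow trace of $V=D_0Y$, and \eqref{basic} then bounds $D_0w$ and $D_0^2\psi$. Thus $\mathfrak B\les\mathfrak R$.

The trace of $D_1Y$ is given by the equation. We conclude by applying \eqref{basic} to $Y$ and $\bar DY$, and absorbing the extra terms in $\mathfrak R$.
\end{proof}

We shall use the following local theorem. It is usually stated for flat time slices. The proofs treat variable coefficients and are unchanged when the fluxes depend smoothly on the coordinates.

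\begin{theorem}[Majda \cite{Ma}, M\'etivier \cite{Me01}]\label{majda}
Consider a symmetrizable system of conservation laws with constant multiplicities, and let $m$ be large. Let the data be of class $H^{m+1/2}$ on each side of a compact front, and satisfy the compatibility conditions to order $m-1$. Suppose that the jump is a Lax shock satisfying the uniform Lopatinski condition. Then there is a local piecewise $H^m$ solution with a single shock. It can be continued as long as the solution on each side and the gradient of the front remain bounded in the Lipschitz norm, and the shock stays in a compact set of uniformly stable shocks.
\end{theorem}

The shocks below satisfy the uniform Lopatinski condition. Indeed, a decaying normal mode of the frozen problem satisfies $|V_w|\les|V_z|$ on the boundary, and so do its derivatives. The three steps in the proof of Lemma \ref{shocklemma} then bound $V$ and $\psi$ by the boundary data, uniformly on the unit sphere of frequencies.

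\section{Birth of the shock}\label{birth}

\subsection{Coordinates at the crease}
Let the crease be $t=t_c(y)$, $q=q_c(y)$, and put $\bn=\nabla_{\S}t_c/r=O(1/\ve)$. Define
\begin{equation}\label{theta}
\th=\frac{t-\varkappa(y)(q-q_c)}{t_c}-1,\qquad \si=\ve\log(1+\th),\qquad x=\frac{q-q^\flat(\th,y)}{L(y)},
\end{equation}
where $q^\flat$ is the position of the curve $u=u_c(y)$. We choose $\varkappa$ and $L$ so that the three speeds $dx/d\th$ on the crease are exactly $\lambda_+=0$, $\lambda_0=-1$ and $\lambda_-=-2$.

At the rest state, \eqref{symbol} gives $\varkappa=|\bn|^2$ and $L=t_c/(1+|\bn|^2)$. The covector $t_c\,d\th$ then has Lorentz norm $-(1+|\bn|^2)$, on the crease and at all later times. The true values differ from these by relative errors $O(\fe)$. Hence $\th$ is a time function, and $\si=s-s_c+O(\fe)$. In this section we also replace $y$ by $y-\th\,c(y)$, with $c=O(\ve^{-C}/L)$, so that $A^a\br\cdot\br=0$ on the crease.

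We work in $0<\si\le\si_0$, so that $\th\le\Lambda:=e^{\si_0/\ve}$. Put
\[
\varrho=\si^{3/2}+L|x|,\qquad \fa=\varrho^{1/3}/L,\qquad \fg=(\fe\th)^{1/10}.
\]
We write $f\preccurlyeq g$ if $f$ and its derivatives under $\th\p_\th$, $\p_y$, $(\varrho/L)\p_x$ are at most $C\ve^{-C}\Lambda^{C_*}g$. These derivatives only cost powers of $\ve$, so $C_*$ does not depend on their number. We fix $\si_0$, depending only on $F$, so small that $\Lambda^{C_*}\le\fe^{-1/100}$ for all the values of $C_*$ which occur. Then $\si\preccurlyeq\th\preccurlyeq\si$. In the region $-2\th\le x\les\si^{3/2}/L$, $L|x|\les1$, we have
\begin{equation}\label{gain}
L^{1/2}\fa\preccurlyeq L^{-1/6}\th^{1/3}\preccurlyeq\fg^3 .
\end{equation}

Multiply the system by $L$, and use a frame of eigenvectors at the crease which is orthonormal for $A^0$. From now on $\br$ is the fast vector of this frame. We write $\Pi_+,\Pi_0,\Pi_-$ for the projections at the crease, and $\Pi_s=\Pi_0+\Pi_-$. In terms of Section \ref{prelim}, $\br$ is multiplied by $(1+|\bn|^2)^{1/2}$ and the slow vectors acquire a fast part $O(|\bn|)$. Hence, with $b_0=(1+|\bn|^2)^{-1/2}(1+\th)^{-1}$,
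\begin{equation}\label{matrices}
A^0-I,\quad A^1+\Pi_0+2\Pi_-,\quad A^a\br\cdot\br\ \preccurlyeq\ \fa,\qquad A^a=O(b_0),\qquad |\Pi_sA^a\eta_a\br|\approx b_0|\eta| .
\end{equation}

Now measure $u$ from $u_c$. By Proposition \ref{classical}, the classical solution is parametrized by
\[
Lx=\bar X(\si,u,y)=\alpha u^3-\alpha'\si u+O(u^4+\si u^2+\si^2|u|),\qquad \alpha,\alpha'\ge c .
\]
The smallest and largest roots $u_\mp$ define the \emph{back} and \emph{front} states $U^-$ and $U^+$. Rescaling $(u,\si)$ by $(\varrho^{1/3},\varrho^{2/3})$ shows that $u_\mp$ are symbols of size $\varrho^{1/3}$, and that $\mu\approx\varrho^{2/3}$ on each branch. Also $u_-+u_+=O(\si)$ when $Lx=O(\si^2)$.

The state $U^+$ is an exact solution near the shock and ahead of it. The state $U^-$ is an exact solution behind the horizon $x=H(\th,y)$, and $H+2\th\preccurlyeq\th\fa$. We record three further facts.

(a) By \eqref{transp}, $L\big(\lambda_+(U^-)-\p_\th\bar X/L\big)\preccurlyeq\fe$. It vanishes on the crease together with its $u$-derivative, because the equation gives $(\lambda_+-\p_\th \bar X/L)\,P_+\p_uU=O(\mu)$ there. So it is $\preccurlyeq\fe\varrho^{2/3}$.

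(b) $\Pi_s U^\mp$ is a smooth function of $(\si,u,y)$, of size $\preccurlyeq\fe L^{-3/2}$, whose $u$-derivative vanishes on the crease. So for $Lx=O(\si^2)$,
\[
\Pi_s(U^--U^+)\preccurlyeq\fe\,\th^{3/2}L^{-3/2},\qquad \p_x\Pi_sU^\mp\preccurlyeq\fe\,\th^{-1/2}L^{-1/2}.
\]

(c) The equation $\p_\th\varphi_0=\hat\lambda(U^-,U^+,\eta=0)$ has the form $\p_\si\varphi_0=-\varphi_0/(2\si)+\cdots$. In the variables $\si^{1/2}$ and $L\varphi_0/\si^{3/2}$ this is a regular singular equation. It has a solution with $L\varphi_0=O(\si^2)$, smooth in $(\si^{1/2},y)$, which converges to the Burgers shock.

\subsection{The free boundary problem}
Between the horizon and the shock we set $U=U^-+W$. With $C^a=(A^0)^{-1}A^a$,
\[
\p_\th W+G\p_xW+C^a\p_aW=KW-R .
\]
The matrix $K\preccurlyeq\varrho^{-2/3}$ collects the terms containing derivatives of $U^-$ and of the frame. Linearizing the first equation of \eqref{slow} gives its fast--fast entry:
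\begin{equation}\label{Kpp}
K_{++}=-\p_\th|_u\log\big((1+\th)\mu\big)+\text{a term}\preccurlyeq\fe\varrho^{-2/3}.
\end{equation}
The residual $R$ of $U^-$ satisfies $LP_+R,\ L^{1/2}R\preccurlyeq\fe\si^{n}$ for large $n$, and it vanishes to high order on the horizon.

We map the region to $-2\le\xi\le0$, so that the shock is $\xi=0$, the horizon is $\xi=\xi_-:=-2$, and the material hypersurface issuing from the crease is $\xi=\xi_0:=-1$. Let $\chi_s,\chi_c,\chi_h$ be cut-offs equal to $1$ near $0,-1,-2$ respectively, and supported within distance $1/4$ of these points. Put
\[
\begin{gathered}
x=\Phi=\th\xi+\chi_s\varphi+\chi_h(H+2\th)+\Psi,\qquad J=\p_\xi\Phi,\\
\Theta=\xi+\chi_s\varphi_\th+\chi_h(H_\th+2)+\chi_c(\lambda_0+1).
\end{gathered}
\]
From now on $G,\lambda_j,P_j$ are evaluated at $\eta=\p_y\Phi$. The unknown is $Z=(W,\varphi,\Psi)$, and the equations are
\begin{equation}\label{fbp}
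\begin{gathered}
\cE:=\th\p_\th W+\frac\th J(G-\Theta)\p_\xi W+\th C^a\p_aW-\th KW+\th R=0,\qquad \p_\th\Psi=\chi_c(\lambda_0+1),\\
\eqref{RH}\text{ on }\xi=0,\qquad W=0\text{ on }\xi=-2 .
\end{gathered}
\end{equation}
The second equation says that $\Phi_\th=\Theta$. For every $Z$ with $W=0$ on the horizon, $\lambda_j-\Theta$ vanishes on $\xi=\xi_j$, for $j=0,-$.

The domain is truncated at $q=q_1$. The fast speed is negative there, so this boundary is spacelike and all characteristics leave through it. The approximate solution will be built on a slightly larger domain.

Let $|\xi|_*$ be smooth and nonincreasing, equal to $|\xi|$ on $[-\frac14,0]$ and constant for $\xi\le-\frac12$. Put
\[
\delta=\frac{\ve\si^{1/2}}{(1+\th)L},\qquad \nu=\delta+|\xi|_* .
\]
Then $L\th\nu$ and $\varrho$ agree up to a factor $C/\ve$, and $\th K\preccurlyeq\fa/\nu\preccurlyeq1$.

We claim that
\begin{equation}\label{speed}
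\lambda_+-\Theta\approx\nu,\qquad \th K_{++}=O(1),
\end{equation}
with bounded derivatives under $\th\p_\th$ and $\nu\p_\xi$ (relative to $\nu$ in the first case), and with constants independent of $\ve$ and $\Lambda$. By (a), $\lambda_+-\Theta$ is to leading order $|\xi|$ plus $\ve/((1+\th)L)$ times the Burgers speed relative to the shock. This relative speed is comparable to $\si^{1/2}$ at the shock. Its derivative in $Lx$ lies between $-C/\si$ and $C$. Since $\ve\th/(1+\th)\le\min(\si,\ve)$, the first claim follows. The second follows from \eqref{Kpp}.

\subsection{The approximate solution}
Let $\cO(g)$ be the class of functions whose derivatives under $\th\p_\th$, $\p_y$ and $\nu(\xi+1)(\xi+2)\p_\xi$ are $O(\ve^{-C}g)$. Let $\cO_1(g)$ consist of the continuous $f$ with $f,\nu\p_\xi f\in\cO(g)$. Near $\xi_j$,
\begin{equation}\label{divide}
f\in\cO_1(g)\ \text{ and }\ f|_{\xi=\xi_j}=0\quad\Longleftrightarrow\quad f/(\xi-\xi_j)\in\cO(g).
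\end{equation}
To see this, write the quotient as an average of first derivatives of $f$ along the curve $d\log\th=-4|d\xi|$ which joins the point to $\xi=\xi_j$. This curve stays in the domain.

Write $W_j=\Pi_jW$. Let $\fX^j$ be the space of triples with $W=0$ on $\xi=-2$, $\Psi$ supported in $\operatorname{supp}\chi_c$, and
\[
W_+\in\cO_1(\th L^{-1}\fg^j),\quad W_s\in\cO_1(\th L^{-3/2}\fg^j),\quad \varphi\in\cO(\th^2L^{-1}\fg^j),\quad \Psi\in\cO_1(\th\fg^j).
\]
Let $Z_0=(0,\varphi_0,0)$, and put $\cE_j=\Pi_jP_j\cE$.

\begin{proposition}\label{approx}
For every $n$ and every small $\th_0>0$ there is $Z_a\in Z_0+\fX^2$ with the following properties, uniformly in $\th_0$.
\begin{enumerate}
\item For $\th\ge\th_0$, $Z_a$ satisfies \eqref{fbp} up to errors in $\cO(\fg^n)$. Moreover $\p_\xi\cE_j\in\cO(\fg^n)$ near $\xi_j$.
\item $Z_a$ is smooth, and $W_a$ vanishes to high order on $\xi=-2$. For $\th\le2\th_0$ the estimates hold for all $\nu\p_\xi$-derivatives.
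\end{enumerate}
\end{proposition}

\begin{proof}
With $a_j=(\th/J)(\lambda_j-\Theta)$, we have
\[
\cE_j=\Pi_jP_j\big(\th\p_\th W+a_j\p_\xi W+\th C^a\p_aW-\th KW+\th R\big),
\]
and $\cE=0$ if and only if $\cE_+=\cE_0=\cE_-=0$. We iterate with the model operators
\[
M_j=\th\p_\th+(\xi_j-\xi)\p_\xi\quad(j=0,-),\qquad M_+=\th\p_\th|_{u,y}-\th K_{++},\qquad M_\varphi=\th\p_\th-\th\p_x\hat\lambda .
\]
The last two are evaluated at $Z_0$.

\emph{The slow model.} Let $g=\th L^{-3/2}\fg^l$ with $l>0$. Suppose that $M_jf=f_1\in\cO(g/\nu)$, with $\p_\xi f_1\in\cO(g)$ near $\xi_j$. Prescribe data in $\cO(g)$ on $\xi=0$, and zero data for the characteristics which start on $\xi=-2$. We claim that $f\in\cO_1((1+|\log\th|)g)$.

The operator $M_j$ commutes with $\th\p_\th$ and $\p_y$. Integrate along its characteristics $\th(\xi-\xi_j)=\text{const}$; the logarithm comes from $\int d\xi/\nu$. Away from $\xi_j$, normal derivatives are given by the equation. Near $\xi_j$ we integrate $(M_j-1)\p_\xi f=\p_\xi f_1$. The integral converges because $g$ vanishes faster than $\th$. Derivatives under $(\xi-\xi_j)\p_\xi$ again follow from the equation.

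\emph{The fast model.} Let $g=\th L^{-1}\fg^l$. If $M_+f\in\cO(g)$ and $f=0$ on $\xi=-2$, then $f\in\cO_1(\Lambda^{C_*}g)$. Indeed, $\mu$ is comparable to a constant along each curve $u=\text{const}$, so by \eqref{Kpp} the integrating factor is $\preccurlyeq1$.

Parametrize the curve through $(\th,\xi)$ by $\xi'\in[-2,\xi]$. Its time $\th'$ is determined by $u(\th',\xi')=u(\th,\xi)$, and $\th\p_\th\log|u|\ge c\ve$. Hence the derivatives of $\log\th'$ in $(\log\th,y)$ are $O(\ve^{-C})$. Tangential derivatives of the integral formula therefore only produce tangential derivatives of the source. Normal derivatives follow from the equation and \eqref{speed}.

Finally, $\p_x\hat\lambda<0$, so $M_\varphi^{-1}$ is bounded on $\cO(\th^2L^{-1}\fg^l)$.

\emph{The iteration.} Put $f_j(Z)=M_jW_j-\cE_j$. Write the second condition in \eqref{RH} as $W_s=g_s(Z)$, where $g_s=W_s-\Pi_s(I-\hat P)(U-U^+)$. One step consists of four successive updates, each using the latest values:
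\begin{itemize}
\item solve $M_jW_j=f_j$ for $j=0,-$, with boundary value $g_s$;
\item solve $M_+W_+=f_+$;
\item solve $M_\varphi(\varphi-\varphi_0)=\th\hat\lambda-\th\p_\th\varphi_0-\th(\p_x\hat\lambda)_{Z_0}(\varphi-\varphi_0)$;
\item integrate $\p_\th\Psi=\chi_c(\lambda_0+1)$ from $\th=0$.
\end{itemize}
The condition $W=0$ on the horizon is preserved, since $f_-$ vanishes there.

On $Z_0+\fX^2$, \eqref{matrices} and (a) give
\[
P_j-\Pi_j\preccurlyeq\fa,\qquad a_j-(\xi_j-\xi)\preccurlyeq\fg^2\quad(j=0,-).
\]
Moreover $a_+$ differs from the speed in $M_+$ by $\preccurlyeq\fg^2\nu$, and $\th K_{++}$ differs from its value at $Z_0$ by $\preccurlyeq\fg^2$.

Now vary $Z$ by $\dot Z\in\fX^l$, with $l\ge2$. The coefficients then change by $\fg^l$ times their own size, and they multiply $W$, which is of order $\fg^2$. In the slow equations the fast component enters only with a factor $\preccurlyeq\fa/\nu$. In the fast equation its angular derivatives enter with a factor $\preccurlyeq\th\fa$. Using \eqref{gain} and (b), we find for the variations of the four sources
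\[
\begin{gathered}
\nu\dot f_0,\ \nu\dot f_-,\ \dot g_s\preccurlyeq\th L^{-3/2}\fg^{l+2},\qquad \dot f_+\preccurlyeq\th L^{-1}\fg^{l+2}+|\dot W_s|,\\
M_\varphi\dot\varphi\preccurlyeq\th|\dot W|+\th^2L^{-1}\fg^{l+2},\qquad \dot\lambda_0\preccurlyeq\fg^{l+2}\ \text{ on }\operatorname{supp}\chi_c .
\end{gathered}
\]
Near $\xi_j$, the only normal derivative in $f_j$ has a coefficient which vanishes on $\xi_j$. So by \eqref{divide}, $\p_\xi\dot f_j$ obeys the same bound there.

One factor $\fg$ absorbs the logarithm and the constants in $\preccurlyeq$. Hence one step maps differences in $\fX^l$ to differences in $\fX^{l+1}$. By (b), (c) and the bound on $R$, the first iterate of $Z_0$ lies in $Z_0+\fX^2$. The errors of the $l$-th iterate are bounded by its distance to the next one, times a fixed power of $L$ and $\th^{-1}$. Such powers are bounded by a power of $\fg^{-1}$. This gives (1) for $l$ large.

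To obtain (2), multiply $g_s$ and $R$ throughout by $\zeta(\th/\th_0)$, where $\zeta=0$ on $(0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. This does not affect the estimates. Then $W=0$ for $\th\le\th_0/2$, and all iterates are smooth. Their normal derivatives on the horizon vanish, by induction, as those of $R$ do. For $\th\le2\th_0$, commuting $M_j$ with $\p_\xi^l$ only costs a factor $4^l$.
\end{proof}

\subsection{Stability}
Let $Z$ be a smooth solution of \eqref{fbp} for $\th\ge\th_0$, $\si\le\si_1$, where $\si_1\le\si_0$. Suppose that $\dot Z=Z-Z_a$ vanishes to high order at $\th=\th_0$. We set
\[
\dot W=w\br+\nu^{1/2}z,\quad Y=(w,z),\qquad \dot\varphi=\wp_c\th\psi,\qquad \dot\Psi=\mathfrak k\,\th\,\Xi,
\]
where $\mathfrak k\preccurlyeq1$ is a constant bounding $|\p_U\lambda_0|$. We use the fields
\[
D_0=\th\p_\th,\qquad D_1=\nu\p_\xi,\qquad D_a=\th\nu^{1/2}b_0\p_a,
\]
and define
\[
\sz{l}=|D^{\le l}Y|+|D^{\le l}\Xi|+|D_1D^{\le l-1}\Xi|+|D_1D^{\le l-2}Y| .
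\]

\begin{proposition}\label{stab}
Let $k$ be large and $m=\lfloor k/2\rfloor+4$. For $n_0$ large, and then $n$ large, the bound $\sz{m}+|D^{\le m+1}\psi|\le\fg^{n_0}$ implies
\[
\sz{k-5}+|D^{\le k-4}\psi|\le\fg^{n_0+1},
\]
uniformly in $\th_0$ and $\si_1$.
\end{proposition}

\begin{proof}
Multiply $\cE$ by $(J/\th)A^0$, subtract the equations for $Z$ and $Z_a$, and conjugate by $\diag(1,\nu^{1/2})$. In $Z_a$ we may replace $\Theta$ by $\Phi_\th$, at the cost of an error $O(\fg^n)$. By \eqref{matrices} and \eqref{speed}, the result is a symmetric system for $Y$ with
\[
\begin{gathered}
\sA^0=\tfrac J\th\diag(1,\nu I)+o(1),\qquad \sA^1=\diag\Big(\frac{\lambda_+-\Theta}\nu,\ \lambda_0-\Theta,\ \lambda_--\Theta\Big)+o(1),\\
\sA^a=\begin{pmatrix}0&(b^a)^T\\ b^a&O(\nu^{1/2})\end{pmatrix}+o(1),
\end{gathered}
\]
where $b^a=\Pi_sA^a\br/b_0$, and with bounded zero-order terms. The $o(1)$ terms come from $\fa\nu^{-1/2}\preccurlyeq\fa^{1/2}$.

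The terms in $\dot\varphi$, $\dot\Psi$ and their first derivatives all carry a factor $W_a$, $\p W_a$ or $\p R$. Their coefficients are $o(1)$, since $W_{a,+}\preccurlyeq\fg^2\nu$ and $W_{a,s}\preccurlyeq\fg^2\nu^{3/2}$. By \eqref{linRH} and (b), the boundary conditions have the form \eqref{bc}, with $\beta=(\lambda_+-\varphi_\th)/\delta$.

All these bounds persist under tangential differentiation, with constants independent of $\ve$ and $\Lambda$. For $n_0$ large, the dependence of the coefficients on $\dot Z$ is negligible at order $m$. Each Leibniz term below has at most one factor of order greater than $m$.

We take $\varpi=a_0\log\th+\log\nu$, with $a_0$ large. Then $\sA^\beta D_\beta\varpi\ge c$. For $\xi\le-\frac12$ the weight is independent of $\xi$, and $D$ commutes with $\p_\xi$. Put
\[
E=\|\sz{k}\|^2,\qquad \mathfrak B=|D^{\le k}Y|_\Gamma^2+|D^{\le k+1}\psi|_\Gamma^2 .
\]
We call a term \emph{controlled} if its squared norm is at most $C_k(E+N^{-1}\mathfrak B)$, plus the contribution of the errors of $Z_a$. We use smooth cut-offs to the zones $[-\frac34,0]$, $[-\frac32,-\frac12]$ and $[-2,-\frac54]$. Their commutators are controlled.

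\emph{1. The zone of the shock.} Here $\Xi=0$ and $\sA^1$ is invertible. So normal derivatives of $Y$ can be traded for tangential ones. Apply Lemma \ref{shocklemma} to $D^\gamma Y$ and $D^\gamma\psi$, for $|\gamma|\le k-1$. The source and its first derivatives contain at most $k$ derivatives of $Y$ and $k+1$ derivatives of $\psi$. The latter are controlled, because
\[
\|\chi_s(\nu/\delta)^Cf(\th,y)\|^2\les N^{-1}|f|_\Gamma^2 .
\]
The boundary commutators are of lower order, and gain a factor $N^{-1}$ by Hardy's inequality. Thus $\mathfrak B$, and $N$ times the part of $E$ in this zone, are bounded by controlled terms.

\emph{2. Tangential derivatives near $\xi_j$.} Put $g=\lambda_j-\Theta$ and $\cA=A^0(G-\Theta)$. Then
\[
|g|\approx|\xi-\xi_j|,\qquad |\cA V|\approx|(I-P_j)V|+|gV| .
\]
Differentiating the equation $k-1$ times shows that $\cA\p_\xi D^{k-1}\dot W$ is controlled.

After $k$ derivatives, two kinds of terms are not controlled. Those with $k+1$ derivatives of $\dot\Psi$ are removed by the identity \eqref{good}; the operator applied to $\p_xW$ is bounded, by the equation differentiated in $x$. The others are $(D\cA)\p_\xi D^{k-1}\dot W$. We have $\cA P_j=gA^0P_j$, and $Dg=O(g)$ by \eqref{divide}. Hence
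\[
(D\cA)V=-\cA\,(DP_j)P_jV+O(|\cA V|).
\]
For $D^\gamma=D_{i_1}\cdots D_{i_k}$, let $D^{\gamma\setminus l}$ denote the product with the $l$-th factor omitted. It follows that
\[
V=D^\gamma\dot W-\frac{\p_\xi W}{J}D^\gamma\dot\Psi-\sum_{l=1}^k(D_{i_l}P_j)P_j\,D^{\gamma\setminus l}\dot W
\]
solves the symmetric system with a controlled source. It vanishes on the horizon. So $N\|V\|^2$ is bounded by controlled terms.

\emph{3. The function $\Xi$.} The equation for $\Psi$ is a transport equation along $\mathcal T=D_0-\th\chi_c\p_\eta\lambda_0\cdot\p_y$. It shows at once that $\mathcal TD^{\le k}\Xi$ is controlled.

In $\mathcal TD^{k-1}\p_\xi\Xi$, the only doubtful term is $\mathfrak k^{-1}\p_U\lambda_0\cdot\p_\xi D^{k-1}\dot W$. The material speed is linearly degenerate, that is, $\p_U\lambda_0\,P_0=0$. So this term is bounded by $|\cA\p_\xi D^{k-1}\dot W|$, which is controlled. Integrating along $\mathcal T$ gains a factor $N$ for both quantities.

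\emph{4. The normal derivative near $\xi_j$.} Put $W'=(\th/J)\p_\xi W$ and $\Omega_j=P_jW'$. The equation expresses $(I-P_j)W'$ through $W$, $\Psi$ and their first tangential derivatives. Since $\lambda_j$ has constant multiplicity, $P_jC^aP_j=c^aP_j$ with $c^a$ scalar. Differentiate $P_j\cE=0$ in $\xi$ and use $\p_\xi W=(J/\th)W'$. No derivative $\p_\xi J$ appears, and we obtain
\[
\tfrac J\th(\th\p_\th+\th c^a\p_a)\Omega_j+g\,\p_\xi\Omega_j=\mathcal Q .
\]
Here $\mathcal Q$ is a smooth function of $D^{\le2}W$, $D^{\le2}\Psi$, $\p_\xi W$ and $\p_\xi D^{\le1}\Psi$. By Proposition \ref{approx}(1), $Z_a$ satisfies the same equation up to $O(\fg^n)$.

Divide by $g/(\xi_j-\xi)\approx1$. The coefficient of $\p_\xi$ is then the same for $Z$ and $Z_a$, and it commutes with $D$. Near $\xi_0$ the divisor is $1$. Near $\xi_-$ it is an average, over earlier times, of first derivatives of $g$, as in \eqref{divide}. Such averaging is bounded in our norm, uniformly in $N$. After subtracting and applying $D^{\le k-2}$, the source is therefore controlled. So $N\|D^{\le k-2}\dot\Omega_j\|^2$ is bounded by controlled terms.

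\emph{5. Conclusion.} Lower-order tangential derivatives gain a factor $N$ by Hardy's inequality. Steps 1--4 thus give
\[
NE+\mathfrak B\le C_k(E+N^{-1}\mathfrak B)+\text{errors}.
\]
Fix $N$ large. The weight and the scales of the vector fields are bounded above and below by fixed powers of $\fg$. So Sobolev's inequality in $(\th,y)$, with one derivative in $\xi$, gives
\[
|D^{\le k-4}(Y,\Xi,\psi)|\les\fg^{n-C},
\]
with $C$ independent of $n$.

For the normal derivatives, repeat Steps 3 and 4 at order $k-5$ in the supremum norm, integrating along characteristics with the weight $\fg^{-n_0-2}$. This weight gains a factor $C/n_0$, which absorbs the normal derivatives on the right-hand side when $n_0$ is large. In the zone of the shock we use the equation. The claim follows for $n$ large, since $\fg=o(1)$.
\end{proof}

\begin{proposition}\label{born}
For every small $\th_0>0$, \eqref{fbp} has a solution on $\th\ge\th_0$, $\si\le\si_0$, $q\ge q_1$, such that $Z-Z_a$ and $D_1(Z-Z_a)$ are $O(\fg^{n_0})$ with all tangential derivatives, uniformly in $\th_0$.
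\end{proposition}

\begin{proof}
We first correct $Z_a(\th_0)$ to compatible data. The $l$-th compatibility condition at the shock prescribes the slow part of $\p_\xi^lW$ in terms of lower normal derivatives, because $G-\Theta$ is invertible on the slow modes. By Proposition \ref{approx}, the required corrections are $O(\fg^{n-C})$. We add them as a cut-off polynomial in $\xi$.

These data match $U^-$ to high order across the horizon. Theorem \ref{majda} gives a local solution. By uniqueness in domains of dependence, it equals $U^-$ behind the horizon and $U^+$ ahead of the shock. The function $\Psi$ is found by solving its transport equation.

At $\th_0$, the derivatives of this solution differ from those of $Z_a$ by $O(\fg^{n-C})$. We add a cut-off Taylor polynomial in $\th$ to $Z_a$, so that the difference vanishes to high order there. Proposition \ref{stab} and the continuation criterion of Theorem \ref{majda} now extend the solution to $\si=\si_0$.
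\end{proof}

\section{Decay and comparison estimates}\label{decay}

For $\si\ge\si_0/2$ the horizon and the material hypersurface have left $\Omega$. So the solution of Proposition \ref{born} is smooth behind the shock. In the variables of \eqref{slow}, on $\si_0/2\le\si\le\si_0$, it converges to the Burgers solution with all derivatives, uniformly in $\th_0$.

We use the coordinates $(\si,q,y)$, with the original angles. The system keeps the form \eqref{slow}, with $\fe$ replaced by $\fe(\si)=e^{-c(1+\si)/\ve}$. Here $c>0$ depends only on $F$. The front state is given by Proposition \ref{classical} until the shock leaves $q\le1$, and it vanishes afterwards.

Write the shock as $q=\varphi(\si,y)$, and set
\[
q=q_1+(1+\xi)(\varphi-q_1),\qquad \hat Y=(\si^{1/2}w,\si^{3/4}z),\qquad \ell=\si^{-1/2}(\varphi-q_1),
\]
with $-1\le\xi\le0$. All $C^m$ norms in this section refer to the derivatives $\p=(\si\p_\si,\p_\xi,\p_y)$. For the Burgers solution, $\hat Y$ and $\ell$ are bounded in every $C^m$, and $\ell\ge c$. After division by $\ell$, the system reads
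\begin{equation}\label{late}
\hat\sA^0\si\p_\si\hat Y+\hat\sA^1\p_\xi\hat Y+\hat h\hat\sA^a\p_a\hat Y+\hat\sB\hat Y=0,\qquad \hat h=h\si^{3/4}.
\end{equation}
Its coefficients are smooth bounded functions of $\hat Y$, $\ell$, $\si\p_\si\ell$ and $\hat h\p_y\ell$. Up to $O(\fe(\si))$, we have $\hat\sA^0=\diag(1,0)$ and $\hat\sA^1=\diag(\beta,-\sD/\ell)$, and $\hat\sA^a$ is as in \eqref{slow}. On $\xi=0$,
\[
\beta=\si^{1/2}(w-\varphi_\si)/\ell\ge c .
\]

\begin{proposition}\label{global}
Let $k$ be large, depending only on $F$, and let $m=\lfloor k/2\rfloor+4$. For small $\ve$ the solution extends to all $\si\ge\si_0$. Its $C^m$ distance to the Burgers solution is $o(1)$, uniformly in $\si$ and $\th_0$. For large $s$,
\begin{equation}\label{asym}
w=\frac{q+O(1)}{s},\qquad \varphi=\sqrt{2M_\ve s}+O(1),
\end{equation}
and $M_\ve\to M$ in $C^m(\S)$.
\end{proposition}

\begin{proof}
Assume that up to some time the $C^m$ distance is less than a small constant, and that the boundary $q=q_1$ is spacelike.

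\emph{1. High norms.} Put $\epsilon=\ve/\si$, and let
\[
D_0=\ve\p_\si,\qquad D_1=\epsilon\p_\xi,\qquad D_a=\epsilon\hat h\p_a,\qquad \varpi=\si(a_0-\xi)/\ve .
\]
Multiplied by $\epsilon$, \eqref{late} satisfies the hypotheses of Lemma \ref{shocklemma} if $a_0$ is large. Note that $D_0\log\hat h$ is bounded. The constants depend only on $F$ and $\si_0$.

Let $\gamma$ be tangential, with $|\gamma|\le k$. Apply $\p^\gamma$ to \eqref{late} and to \eqref{RH}, and put $Y^\gamma=\p^\gamma\hat Y$ and $\psi^\gamma=\p^\gamma\ell/\epsilon$. By \eqref{linRH}, these satisfy \eqref{bc}.

Every commutator is small. Indeed, the interior source is $\epsilon$ times a sum of terms in $\p^{\le k}\hat Y$ and $D^{\le1}\psi^{\gamma'}$, with $|\gamma'|\le k$, and of bounded terms. The boundary data contain only $\p^{\le k-1}\hat Y$, $\p^{\le k}\ell$, $\hat h\p_y\p^{\le k-1}\ell$ and bounded terms. We have $\p^{\gamma'}\ell=\epsilon\psi^{\gamma'}$ and $D=O(\epsilon)\p$. Also, by Hardy's inequality, $|\p^{k-1}\hat Y|_\Gamma\les\ve|\p^k\hat Y|_\Gamma$.

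For $\gamma$ containing $\p_\xi$ we argue in two zones. Near the shock $\hat\sA^1$ is invertible, and we use the equation. Away from the shock we apply Lemma \ref{shocklemma} with a cut-off in $\xi$, whose commutator is $O(\epsilon)$. We also use a cut-off in $\si$ between $\si_0/2$ and $\si_0$, where the solution is already known.

Summing over $\gamma$, all terms whose constants depend on $k$ carry a factor $\ve$. They are absorbed, with $N$ \emph{independent of $k$}. Since $\varpi\les\si/\ve$, Sobolev's inequality yields
\[
|\p^{\le k-3}(\hat Y,\ell)|\le C_k\,e^{C_0\si/\ve},\qquad C_0\text{ independent of }k .
\]
Interpolate between this bound and the assumed one in $C^m$, on the interval $[\si/2,\si]$. For $k$ large,
\[
|\p^{\le m+2}(\hat Y,\ell)|\les\fe(\si)^{-1/2}.
\]

\emph{2. Low norms.} It follows that, in $C^{m+1}$, with errors $O(\fe(\si)^{1/3})$,
\begin{equation}\label{forced}
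\p_\si w+w\p_qw=0,\qquad \varphi_\si=\tfrac12(w+w^+),\qquad \p_qz=0,\qquad z|_{\xi=0}=0 .
\end{equation}
In particular $z=O(\fe(\si)^{1/3})$.

On a bounded interval of $\si$, the characteristics of $w$ leave the domain through both boundaries, and $1+sF'>0$ on them, by Definition \ref{adm}. Integration along characteristics, and of the equation for $\varphi$, shows that the $C^m$ distance to the Burgers solution is $o(1)$.

We choose this interval so long that afterwards $w^+=0$, and the remaining characteristics come from the region where $F'\ge c$. With the same errors we may identify $s$ with $\si+s_c(y)$. Put $\mathcal G=sw-q$. Then \eqref{forced} becomes
\begin{equation}\label{Geq}
\p_\si\mathcal G+w\,\p_q\mathcal G=O(s\,\fe(\si)^{1/3}),\qquad
\p_\si\frac{\varphi}{\sqrt s}=\frac{\mathcal G|_{q=\varphi}}{2s^{3/2}}+O(\fe(\si)^{1/3}).
\end{equation}
For the Burgers solution $\mathcal G_B=-u$. Its $y$-derivatives are bounded, and all its derivatives containing $\p_q$ are $O(1/s)$.

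Commute the equation for $\mathcal G-\mathcal G_B$ with $(s^{1/2}\p_q)^i\p_y^j$. We have $w=(q+\mathcal G)/s$. The part $q/s$, together with the derivative of $s^{i/2}$, produces the damping term $i/(2s)$. All other terms have coefficients $O(s^{-3/2})$, which are integrable. Hence $(s^{1/2}\p_q)^i\p_y^j(\mathcal G-\mathcal G_B)=o(1)$ for $i+j\le m$, uniformly in time.

The second equation in \eqref{Geq} and its $y$-derivatives also have coefficients $O(s^{-3/2})$. So $(\varphi-\varphi_B)/\sqrt s=o(1)$ in $C^m(\S)$. Derivatives in $\si$ are recovered from the equations. On $q=q_1$ we get $w\le-c/s$, which dominates the terms $O(\fe(\si))$. So this boundary is strictly spacelike.

Both assumptions are thus improved, and Theorem \ref{majda} continues the solution for all $\si$. By \eqref{Geq}, $\mathcal G$ is bounded, and $\varphi/\sqrt s$ converges in $C^m(\S)$ at the rate $s^{-1/2}$. We define $\sqrt{2M_\ve}$ to be its limit. For the Burgers solution the limit is $\sqrt{2M}$. This proves \eqref{asym}.
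\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The parameters are chosen in the following order. The profile $F$ determines $s_1$, $s_3$ and $\si_0$. Next we fix the number of derivatives in Proposition \ref{global}, large in terms of $F$ and of the integer $k$ in the theorem. Then we fix the integers $k$, $N$, $n_0$ and $n$ of Proposition \ref{stab}. Then we fix the number of derivatives in Propositions \ref{classical} and \ref{early}. Finally we take $\ve$ small.

Propositions \ref{early} and \ref{classical} give the solution for $\th\le0$, behind the horizon, and ahead of the shock. For each small $\th_0$, Propositions \ref{born} and \ref{global} give a solution between the horizon and the shock, for all $\th\ge\th_0$ and $q\ge q_1$.

On compact subsets of $\{\th>0\}$ these solutions are uniformly Lipschitz. They are uniformly smooth near the shock, because normal derivatives there are determined by the equation. By the Arzel\`a--Ascoli theorem, a subsequence converges as $\th_0\to0$. The limit inherits all the estimates. It solves \eqref{euler}, it is continuous across the horizon, and it satisfies \eqref{RH}.

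We glue the limit to the classical solution. The result is bounded, and the crease has codimension two, so it is a weak solution in all of $\Omega$. On the crease $\mu=0$ and $\p_uw\ne0$, so the gradient blows up there. Also $\ve\log t_c=s_c\to\tau_*$. This proves (1).

The estimates of Sections \ref{birth} and \ref{decay} give
\[
\lambda_+(U^+)<\varphi_\th<\lambda_+(U),\qquad \lambda_0(U)<\varphi_\th
\]
on $\Gamma$. These are the Lax inequalities. For a weak Lax shock in a genuinely nonlinear gas the entropy increases, by the Bethe--Weyl formula \cite[Chapter 8]{Da}. This proves (2).

Assertion (3) follows from the comparison with the Burgers solution in Propositions \ref{early}, \ref{classical}, \ref{born} and \ref{global}. Finally,
\[
p-\bar p=\frac{\ve}{\wp t}\big(w+O(t^{-1/2})\big),
\]
and for large $t$ the gas ahead of the shock is at rest. Substituting $s=\ve\log t$ in \eqref{asym} gives (4). \qed

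\begin{thebibliography}{KWYY}
\bibitem[AS1]{AS1} Abbrescia, L. and Speck, J. \emph{The emergence of the singular boundary from the crease in $3D$ compressible Euler flow.} arXiv:2207.07107.
\bibitem[AS2]{AS2} Abbrescia, L. and Speck, J. \emph{The emergence of the Cauchy horizon from the crease for $3D$ compressible Euler flow.} arXiv:2609.03101.
\bibitem[Al1]{Al89} Alinhac, S. \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels.} Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem[Al2]{Al99} Alinhac, S. \emph{Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions. II.} Acta Math. 182 (1999), 1--23.
\bibitem[BT]{BT} Blokhin, A. and Trakhinin, Y. \emph{Stability of strong discontinuities in fluids and MHD.} Handbook of Mathematical Fluid Dynamics I, North-Holland, 2002.
\bibitem[BDSV]{BDSV} Buckmaster, T., Drivas, T., Shkoller, S. and Vicol, V. \emph{Simultaneous development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth data.} Ann. PDE 8 (2022), Paper 26.
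\bibitem[BSV]{BSV} Buckmaster, T., Shkoller, S. and Vicol, V. \emph{Shock formation and vorticity creation for 3d Euler.} Comm. Pure Appl. Math. 76 (2023), 1965--2072.
\bibitem[Ch1]{Ch07} Christodoulou, D. \emph{The formation of shocks in 3-dimensional fluids.} EMS, 2007.
\bibitem[Ch2]{Ch19} Christodoulou, D. \emph{The shock development problem.} EMS, 2019.
\bibitem[CL]{CL} Christodoulou, D. and Lisibach, A. \emph{Shock development in spherical symmetry.} Ann. PDE 2 (2016).
\bibitem[CM]{CM} Christodoulou, D. and Miao, S. \emph{Compressible flow and Euler's equations.} International Press, 2014.
\bibitem[Da]{Da} Dafermos, C. \emph{Hyperbolic conservation laws in continuum physics.} 4th ed., Springer, 2016.
\bibitem[FM]{FM} Francheteau, J. and M\'etivier, G. \emph{Existence de chocs faibles pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels.} Ast\'erisque 268 (2000).
\bibitem[GR]{GR} Ginsberg, D. and Rodnianski, I. \emph{The stability of irrotational shocks and the Landau law of decay.} arXiv:2403.13568.
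\bibitem[H\"o]{Ho} H\"ormander, L. \emph{Lectures on nonlinear hyperbolic differential equations.} Springer, 1997.
\bibitem[Jo]{Jo} John, F. \emph{Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data.} Comm. Pure Appl. Math. 40 (1987), 79--109.
\bibitem[KWYY]{KWYY} Klainerman, S., Wang, Q., Yang, S. and Yu, P. \emph{Inevitable shock formation for 3-D compressible Euler flows.} arXiv:2608.09843.
\bibitem[La]{La} Landau, L. D. \emph{On shock waves at large distances from the place of their origin.} J. Phys. USSR 9 (1945), 496--500.
\bibitem[Le]{Le} Lebaud, M.-P. \emph{Description de la formation d'un choc dans le $p$-syst\`eme.} J. Math. Pures Appl. 73 (1994), 523--565.
\bibitem[LS]{LS} Luk, J. and Speck, J. \emph{The stability of simple plane-symmetric shock formation for three-dimensional compressible Euler flow with vorticity and entropy.} Anal. PDE 17 (2024).
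\bibitem[Ma]{Ma} Majda, A. \emph{The stability of multidimensional shock fronts} and \emph{The existence of multidimensional shock fronts.} Mem. Amer. Math. Soc. 275 and 281 (1983).
\bibitem[M\'e1]{Me90} M\'etivier, G. \emph{Stabilit\'e multidimensionnelle des chocs faibles.} Comm. Partial Differential Equations 15 (1990), 983--1028.
\bibitem[M\'e2]{Me01} M\'etivier, G. \emph{Stability of multidimensional shocks.} Advances in the theory of shock waves, Birkh\"auser, 2001, 25--103.
\bibitem[SV]{SV} Shkoller, S. and Vicol, V. \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions.} Invent. Math. 237 (2024).
\bibitem[Si]{Si} Sideris, T. \emph{Formation of singularities in three-dimensional compressible fluids.} Comm. Math. Phys. 101 (1985), 475--485.
\bibitem[St]{St} Stein, E. M. \emph{Singular integrals and differentiability properties of functions.} Princeton, 1970.
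\bibitem[Wh]{Wh} Whitham, G. B. \emph{On the propagation of weak shock waves.} J. Fluid Mech. 1 (1956), 290--318.
\bibitem[Yi]{Yi} Yin, H. \emph{Formation and construction of a shock wave for 3-D compressible Euler equations with the spherical initial data.} Nagoya Math. J. 175 (2004), 125--164.
\bibitem[ZK]{ZK} Zabolotskaya, E. A. and Khokhlov, R. V. \emph{Quasi-plane waves in the nonlinear acoustics of confined beams.} Sov. Phys. Acoust. 15 (1969), 35--40.
\end{thebibliography}
\end{document}
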